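\documentclass{amsart}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\def \C {\mathbb{C}}
\def \R {\mathbb{R}}
\def \Z {\mathbb{Z}}
\def \CB {{\mathcal B}}
\def \CN {{\mathcal N}}
\def \CP {{\mathcal P}}
\def \FF {{\mathfrak F}}
\def \su {{\mathfrak{su}}}

\begin{document}

\title[Betti numbers of symplectic $4$-manifolds]{Betti numbers of
symplectic $4$-manifolds with bounded canonical class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Betti numbers of a closed symplectic $4$-manifold with integral
symplectic class are bounded in terms of the square and the symplectic
area of its canonical class, whatever the fundamental group. The bound
follows from a parity theorem for the Seiberg-Witten invariant of an almost
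complex $4$-manifold, which is proved with non-abelian monopoles.
\end{abstract}
\maketitle

\section{Introduction}

On a minimal complex surface of general type, Noether's inequality
$K^2\ge 2p_g-4$ bounds all Betti numbers in terms of the square of the
canonical class $K$. For symplectic $4$-manifolds the square alone bounds
nothing: Gompf \cite{Gompf} realized every finitely presented group by a
manifold with $K^2=0$. The canonical class of a symplectic manifold has a
second measure of size, however, its area $K\cdot\omega$.

If $K$ is torsion, so that both numbers vanish, then $b^+\le 3$ by the
theorem of Bauer \cite{Bauer} and Li \cite{Li}. Our main result is a bound
for all values of the two numbers. Manifolds are connected throughout.

\begin{theorem}\label{main}
Let $(X,\omega)$ be a closed symplectic $4$-manifold with $b^+(X)\ge2$ and
with integral class $[\omega]$. Then
$$b^+(X)\le 5\,(K^2+K\cdot\omega)+60.$$
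For minimal $X$ there are the following refinements.
\begin{enumerate}
\item If $K^2=0$, then $b^+(X)\le 2K\cdot\omega+6$.
\item If $X$ contains no embedded symplectic torus of square zero, then
$$b^+(X)\le 4K^2+11\sqrt{K^2}+29.$$
Here $[\omega]$ need not be integral.
\end{enumerate}
\end{theorem}

The elliptic surfaces $E(n)$, with a fiber of area $1$, have
$b^+=2K\cdot\omega+3$. So (1) is optimal up to the additive constant, and
$K\cdot\omega$ cannot be dropped from the theorem. Neither can $K^2$, by the
examples of Baykur and Van Horn-Morris \cite{BVHM}.

\begin{corollary}\label{finite}
The closed symplectic $4$-manifolds with integral symplectic class and given
values of $K^2$ and $K\cdot\omega$ have bounded Betti numbers.
\end{corollary}

Indeed, the identity $K^2=2\chi+3\sigma$ can be written as
$$4b_1+b^-=5b^++4-K^2.$$

\begin{corollary}
Let $X$ be a closed symplectic $4$-manifold. Suppose that $K$ is a positive
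multiple of $[\omega]$, or that $X$ is aspherical and $\pi_1(X)$ contains no
subgroup $\Z^2$. If $b^+(X)\ge 2$, then $b^+(X)\le 5K^2+60$ and
$b_1(X)\le 6K^2+76$.
\end{corollary}

An exceptional sphere has $K\cdot C=-1$, and a symplectic torus of square
zero has $K\cdot C=0$. Both have positive area, so neither exists in the
first case. In the second case all spheres and tori are null-homologous.
Thus part (2) of the theorem applies.

\begin{corollary}\label{fillings}
Let $Y$ be a closed contact $3$-manifold. The Liouville fillings of $Y$ with
a given value of $2\chi+3\sigma$ have bounded Betti numbers. So do the
Liouville fillings of $Y$ with torsion first Chern class.
\end{corollary}

To see this, fix a concave cap $C$ of $Y$ \cite{EH}, inducing a contact form
$\lambda$. After a small perturbation in the interior and a rescaling, the
class $[\omega_C,\lambda]\in H^2(C,Y;\R)$ is integral. A Liouville filling
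$W$, shrunk and extended by a piece of the symplectization, induces
$\lambda$ as well. The symplectic class of $W\cup C$ is then the image of
$[\omega_C,\lambda]$. Hence it is integral and $K\cdot\omega$ depends on $C$
only, while $K^2$ differs from $2\chi(W)+3\sigma(W)$ by a constant. Now use
\ref{finite} and the Mayer-Vietoris sequence. If $c_1(W)$ is torsion, then
$2\chi(W)+3\sigma(W)$ is determined by the contact structure
\cite{GompfStein}.

\medskip
Like the theorem of Bauer and Li, these bounds come from the parity of a
Seiberg-Witten invariant. Let $X$ be a closed almost complex $4$-manifold
with $b^+\ge2$. Write $K=-c_1(X)$ and $\chi_h=(1-b_1+b^+)/2$. Twisting the
canonical spin$^c$ structure by a class $e\in H^2(X;\Z)$ gives a
Seiberg-Witten moduli space $M_e$ of dimension $e^2-K\cdot e$ inside the
space $\CB_e$ of gauge classes of irreducible configurations. We call $e$
\emph{basic} if the fundamental class of $M_e$ is nonzero in
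$H_*(\CB_e;\Z/2)$. The Seiberg-Witten invariant of $X$ is the signed count of
$M_0$.

\begin{theorem}\label{parity}
Let $X$ be a closed almost complex $4$-manifold with $b^+(X)\ge 2$, and let
$L\in H^2(X;\Z)$ satisfy the following conditions.
\begin{enumerate}
\item[(i)] $L\cdot e>e^2$ for every basic class $e\ne0$.
\item[(ii)] $L^2+K\cdot L+2\chi_h=-2$.
\item[(iii)] $L$ is odd on some spherical class, or $L^2$ is not divisible by
$4$.
\end{enumerate}
If $b^+(X)>2K\cdot L+4$, then the Seiberg-Witten invariant of $X$ is even.
\end{theorem}

The method does not detect perfect fundamental groups. In particular it
leaves open Bauer's question \cite{Bauer} whether a symplectic homology $K3$
surface with $K=0$ is simply connected. Nor are the constants in
\ref{main} expected to be the best.

\begin{question}
Does $b^+\le 2(K^2+K\cdot\omega)+3$ hold under the assumptions of
\ref{main}? Is the number of generators of $\pi_1(X)$ bounded in terms of
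$K^2$ and $K\cdot\omega$?
\end{question}

The first result of this type is due to Morgan and Szab\'o
\cite{MorganSzabo}, for $K=0$ and $b_1=0$. For nonzero $K$, Fintushel and
Stern \cite{FS} and Mari\~no, Moore and Peradze \cite{MMP} conjectured upper
bounds on $\chi_h-K^2$ in terms of the basic classes. Feehan, Kronheimer,
Leness and Mrowka \cite{FKLM} derived such bounds for abundant manifolds from
a conjecture on the contributions of ideal reducible monopoles. Feehan and
Leness \cite{FL} derived them without abundance from a gluing hypothesis.
Both papers are conditional and assume $b_1=0$. Moreover, a bound on
$\chi_h$ controls only the difference $b^+-b_1$. It does not bound either
number, even if $K=0$.

The proof of \ref{parity} uses the non-abelian monopoles of Pidstrigach and
Tyurin \cite{PT} and Okonek and Teleman \cite{OT}. As in \cite{FKLM}, the
bundle is chosen so that the relevant Seiberg-Witten solutions lie in the top
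level. For each point of the Picard torus there is a $1$-dimensional moduli
space, with an odd number of ends at each point of $M_0$. Two further kinds
of ends have to be dealt with, and no gluing theorem is needed for either.
The ends at other Seiberg-Witten moduli spaces cancel, because these spaces
bound in a larger family of equations. The family consists of holonomy
perturbations of the kind used by Kronheimer \cite{Kronheimer}. The ends at
instantons cancel because the $2$-torsion of the Picard torus, a group of
rank $b_1$, acts almost freely on an instanton moduli space of smaller
dimension. This is the step that bounds $b_1$. The same action was used by
Ruberman and Saveliev \cite{RS} to count flat connections on homology tori.

\section{Proof of the parity theorem}

Let $X$ and $L$ be as in \ref{parity}, with $b^+>2K\cdot L+4$. Put $b=b_1(X)$
and $\delta=-L^2-3\chi_h$. By (ii) and the assumptions on $b^+$,
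\begin{equation}\label{small}
2\delta\le b-2\qquad\text{and}\qquad -2\chi_h\le b-2 .
\end{equation}
In this section the cohomology of moduli and parameter spaces is \v Cech
cohomology with coefficients $\Z/2$, and $H^*_c$ denotes compact supports.
Dimension means covering dimension. A separable metric space which is a
countable union of closed sets of dimension at most $k$ has dimension at most
$k$. If it is locally compact, $H^*_c$ vanishes above degree $k$.

Choose a Riemannian metric and a spin$^c$ connection for the canonical
spin$^c$ structure, with spinor bundles $W^\pm$. Regard $L$ as a Hermitian
line bundle and fix a curvature form $F_L$ for it. The gauge classes of
connections on $L$ with this curvature form a torus $T$ of dimension $b$.

\begin{notation}
\begin{enumerate}
\item For $\ell\ge0$ let $E_\ell$ be the Hermitian bundle of rank two with
determinant $L$ and $c_2=-\ell$. A {\rm configuration of level} $\ell$ is a
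unitary connection $A$ on $E_\ell$ with $\mathrm{tr}\,F_A=F_L$, together with
a section $\Phi$ of $W^+\otimes E_\ell$, both of Sobolev class $L^6_1$. The
gauge group consists of all unitary automorphisms of class $L^6_2$.
\item The monopole map is
$$\FF(A,\Phi)=\big(D_A\Phi,\ (F_A^+)_0-q(\Phi)\big).$$
The subscript denotes the traceless part. The form
$q(\Phi)\in\Lambda^+\otimes\su(E_\ell)$ acts by Clifford multiplication as the
part of $\Phi\Phi^*$ which is traceless in both factors.
\item A configuration is {\rm abelian of class} $e$ if $\Phi$ is not
identically zero and has values in $W^+\otimes L_1$, for a parallel line
subbundle $L_1$ with $c_1(L_1)=e$. It is {\rm free} if $\Phi$ is not
identically zero and it is not abelian.
\end{enumerate}
\end{notation}

Free configurations have trivial stabilizer. Abelian ones are stabilized by
the circle acting on $L_1^\perp$, and have level $\ell=e^2-L\cdot e$. So by
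(i), \emph{no basic class other than $0$ is the class of an abelian
configuration}. The gauge classes of abelian configurations of class $e$
form the space $\CB_e\times T$. On it $\FF$ is the Seiberg-Witten map,
perturbed by $F_L^+$.

The index of $\FF$ modulo gauge is the sum of three terms. The traceless part
of the connection contributes $2\delta-8\ell$, the trace part $b-1$, and the
Dirac operator $4\chi_h+L^2-K\cdot L+2\ell$. By (ii) the sum is
\begin{equation}\label{index}
b+1-6\ell .
\end{equation}

\begin{lemma}\label{metric}
The metric and the form $F_L$ can be chosen with the following properties.
\begin{enumerate}
\item No anti-self-dual connection on any $\su(E_\ell)$ is flat or has a
nonzero parallel section. The gauge classes of these connections form a
countable union of manifolds of dimension at most $b-2$.
\item All the moduli spaces $M_e\subset\CB_e$ defined by $\FF$ are regular.
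\end{enumerate}
\end{lemma}

\begin{proof}
The bundle $\su(E_\ell)$ has $w_2\equiv L$ and $p_1=L^2+4\ell$. By (iii) it is
not flat. For a generic metric, the moduli space is regular at all
connections whose holonomy is not contained in $O(2)$, by the theorem of
Freed and Uhlenbeck \cite[\S4.3]{DK}. There it has dimension
$2\delta-8\ell$.

If the holonomy lies in $O(2)$, the curvature is a nonzero anti-self-dual
form with rational periods and with values in a real line bundle $\lambda$.
For a generic metric such a form exists only if $b^+(X;\lambda)=0$, see
\cite[\S4.3]{DK} and, for twisted coefficients, \cite[\S2]{KM}. So $\lambda$
is nontrivial, and the index theorem gives $b_1(X;\lambda)=-2\chi_h$. This is
the dimension of the families in which such connections occur. Now (1)
follows from (\ref{small}).

Varying $F_L$ changes the Seiberg-Witten curvature equation by an arbitrary
element of $d^+\Omega^1$. Let $(\psi,\eta)$ lie in the cokernel of the
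linearization with this parameter included. Then $\eta\perp d^+\Omega^1$.
Variation of the connection gives $\psi=0$ on the dense set where the spinor
does not vanish. Variation of the spinor then gives $\eta=0$. So (2) holds for
generic $F_L$.
\end{proof}

We now define the perturbations. Put
$\hat\Phi=(1+|\Phi|^2)^{-1/2}\Phi$. Let $f_t$ be a smooth isotopy of $X$
starting at the identity, and $s$ a smooth section of the dual of $W^+$ with
$|s|\le1$. Transport the vector $s(\hat\Phi)(f_1(x))$ back to $x$ along the
path $f_t(x)$, using $A$. This defines a continuous section of $E_\ell$.
Choose a countable dense set of data $(f_t,s)$ and enumerate all pairs of the
resulting sections. We get uniformly bounded, gauge equivariant
homomorphisms
$$g_j=g_j(A,\Phi):\C^2\to E_\ell,\qquad j=1,2,\dots$$
For a continuous section $\beta_j=(\psi_j,\eta_j)$ of
$(W^-\otimes\C^2)\oplus(\Lambda^+\otimes\mathfrak u(2))$ write
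$$g_j\cdot\beta_j=\big(g_j\psi_j,\ (g_j\eta_jg_j^*)_0\big).$$
Let $\CP$ be the separable Banach space of sequences $\beta=(\beta_j)$ with
$\sum C_j\|\beta_j\|_{C^0}<\infty$. The equations to be considered are
\begin{equation}\label{monopole}
\FF(A,\Phi)=Q(\beta)+Q'(\beta'),\qquad \beta,\beta'\in\CP,
\end{equation}
where
$$Q(\beta)=\sum_j g_j\cdot\beta_j,\qquad
Q'(\beta')=\sum_j|\det g_j|^2\,g_j\cdot\beta'_j .$$
Each summand is a smooth function of $(A,\Phi)$ in the $C^0$-topology, and
each of its derivatives is bounded. We take $C_j\ge1$ large enough to
dominate the first $j$ derivatives of the $j$-th summands. Then the sums are
smooth maps to $C^0$. Since $L^6_1\subset C^0$ is compact, the index
(\ref{index}) is unchanged. Both sums vanish if $\Phi=0$.

\begin{lemma}\label{onto}
At a free configuration, $Q'$ maps $\CP$ onto the continuous sections of the
target bundle of $\FF$. At an abelian configuration $Q'$ vanishes, and $Q$
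maps $\CP$ onto the continuous sections of the target bundle of the
Seiberg-Witten map.
\end{lemma}

\begin{proof}
Every smooth path starting at $x$ is the track of $x$ under some isotopy. So
the images of the maps $g_j(x)$ span the smallest subspace of the fiber which
contains all parallel transports of all components of $\Phi$. These subspaces
form a parallel subbundle. In the free case it is $E_\ell$, so at each point
some $g_j$ is invertible. In the abelian case it is $L_1$, so all $\det g_j$
vanish and at each point some $g_j$ maps onto $L_1$. Now use a partition of
unity.
\end{proof}

The next lemma is Uhlenbeck's compactness theorem in our setting, compare
\cite[\S4.4]{DK} and \cite[\S3]{Kronheimer}.

\begin{lemma}\label{compact}
For bounded parameters, the levels and the abelian classes of solutions of
{\rm(\ref{monopole})} range over finite sets. A sequence of solutions of level
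$\ell$ with convergent parameters has a subsequence which converges, modulo
gauge and in $L^6_{1,loc}$ outside a finite set $Z$, to a solution of some
level $\ell'\ge\ell$. The set $Z$ can be taken empty if $\ell'=\ell$. This is
the case for abelian solutions, whose limit is abelian of the same class.
\end{lemma}

\begin{proof}
We have $D_A\Phi=\Psi$ and $(F_A^+)_0=q(\Phi)+\Omega$, with $\Psi$ and $\Omega$
uniformly bounded. Also $|q(\Phi)|\ge c|\Phi|^2$ for some $c>0$. Test the
weak Weitzenb\"ock formula against $|\Phi|^8\Phi$. With constants independent
of the solution, this gives
$$\int 2|\Phi|^6\big|d|\Phi|^2\big|^2+c|\Phi|^{12}
\le C\int|\Phi|^{10}+|\Phi|^8+|\Phi|^7\big|d|\Phi|^2\big| .$$
The last term is absorbed by the first, up to a multiple of $|\Phi|^8$. So
$\Phi$ is bounded in $L^{12}$ and $F_A^+$ in $L^6$. The Chern-Weil formula
now bounds both $\ell$ and $\|F_A\|_{L^2}$. The latter bound leaves finitely
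many abelian classes.

Pass to a subsequence for which $|F_A|^2$ converges as a measure, and let $Z$
be the finite set of atoms of the limit exceeding the threshold of
Uhlenbeck's gauge theorem \cite{U1}. Near any other point there are Coulomb
gauges. In them the $L^6$-bound on $F_A^+$ bounds $A$ in $L^6_1$, and the
Dirac equation bounds $\Phi$ in $L^6_1$. After patching, a subsequence
converges on $X\setminus Z$, weakly in $L^6_{1,loc}$ and uniformly on compact
sets. For almost every $x$, the paths defining the $g_j(x)$ miss $Z$. By
dominated convergence the right hand side of (\ref{monopole}) converges in
$L^6$. Ellipticity then yields strong local convergence modulo gauge.

The limit connection has curvature in $L^2$. It therefore extends over $Z$ as
an $L^2_1$-connection on some bundle $E_{\ell'}$ \cite[Theorem 2.1]{U2}. Its
self-dual curvature is in $L^6$, so it is of class $L^6_1$ in Coulomb gauge.
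The spinor lies in $L^{12}$, hence solves its Dirac equation weakly across
$Z$ and is in $L^6_1$ too. Thus the limit solves (\ref{monopole}). As $F_A^+$
does not concentrate, the Chern-Weil formula shows that $\ell'-\ell$ is a
positive multiple of the energy lost at $Z$.

For abelian solutions, linear elliptic estimates bound the whole curvature in
$L^6$, so no energy is lost. The limit spinor is nonzero by \ref{metric}(1).
\end{proof}

We topologize the solutions of all levels together, disregarding the position
of the set $Z$. For configurations $(A,\Phi)$ and $(A',\Phi')$ consider the
$L^2_1$-homomorphisms $u:E_\ell\to E_{\ell'}$ which almost everywhere are a
unitary map times a number $|u|\in[0,1]$. Define the distance as the infimum
over such $u$ of
$$\|\nabla u\|_{L^2}+\big\|1-|u|\big\|_{L^2}
+\big\||u|\Phi'-u\Phi\big\|_{L^2}.$$
Adjoints and compositions give symmetry and the triangle inequality. If the
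distance is zero, a weak limit of a minimizing sequence is a gauge
equivalence. So we have a metric on gauge classes. The sequences in
\ref{compact} converge in this metric: multiply the bundle identifications by
cutoff functions which vanish near $Z$ and have small gradient in $L^2$.

Consequently the solutions form a metric space which is proper over the
parameters. The map to $T$ given by $\det A$ is continuous. Each level carries
its usual topology, and level zero is open. The solutions with $\Phi=0$ form
a closed set $I$, independent of the parameters. The abelian solutions of
each class form a closed set as well.

The next two lemmas dispose of these closed sets.

\begin{lemma}\label{instantons}
The generator $\xi$ of $H^b(T)$ pulls back to zero in $H^b(I)$.
\end{lemma}

\begin{proof}
Let $\bar M$ be the fiber of $I\to T$ over a base point. It is compact, and
$\dim\bar M\le b-2$ by \ref{metric}. Let $J=H^1(X;\R)/H^1(X;\Z)$, viewed as a
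group of flat line bundles, and let $G\cong(\Z/2)^b$ be its $2$-torsion
subgroup. Tensoring a connection with $P\in J$ multiplies its determinant by
$P^2$. Hence
$$\bar M\times J\to I,\qquad (A,P)\mapsto A\otimes P,$$
is a $G$-covering, namely the pullback of the squaring map $J\to T$. The ring
$H^*(T)$ is generated by characteristic classes of this last covering. It
therefore suffices to find an equivariant map from $\bar M\times J$ to a
compact free $G$-space $S$ of dimension less than $b$. For then the pullback
of $\xi$ comes from $H^b(S/G)=0$.

If $g\in G\setminus\{1\}$ fixes $A\in\bar M$, then $\su(E_\ell)$ contains the
real line bundle corresponding to $g$ as a parallel subbundle. Two different
such $g$ would make $\su(E_\ell)$ flat. So the closed sets $\bar M^g$ are
disjoint. Choose $G$-invariant functions $\rho_g:\bar M\to[0,1]$ with disjoint
supports and with $\rho_g=1$ on $\bar M^g$. Choose characters
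$\chi_g:J\to S^1$ with $\chi_g(g)=-1$. Let $S$ be the image of the map
$$\bar M\times J\to\bar M\times\prod_{g\ne1}\C,\qquad
(A,P)\mapsto\big(A,(\rho_g(A)\chi_g(P))_g\big).$$
This map is equivariant if $G$ acts on the factor with index $g$ through
$\chi_g$, and the action on $S$ is free. The space $S$ is the union of a
closed subset of $\bar M$ and of products of open subsets of $\bar M$ with a
circle. Thus $\dim S\le b-1$.
\end{proof}

Given a smooth map $\beta:V\to\CP$, let $M_e^V\subset\CB_e\times V$ be the
space of solutions of the Seiberg-Witten equations perturbed by
$Q(\beta(v))$. By \ref{onto}, the abelian solutions of (\ref{monopole}) of
class $e$ form the space $M_e^V\times T$, whatever $\beta'$ is.

\begin{lemma}\label{abelian}
There are a convex open neighborhood $V$ of $0$ in some $\R^m$ and a bounded
smooth map $\beta:V\to\CP$, vanishing near $0$, with the following property.
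For every $e\ne0$ with $e^2\ge L\cdot e$, the generator $\tau$ of $H^m_c(V)$
pulls back to zero in $H^m_c(M_e^V)$.
\end{lemma}

\begin{proof}
If $M_e$ is empty, the claim holds for every choice of $V$ and $\beta$, since
$\tau$ can be supported near $0$. This leaves finitely many classes $e$. None
of them is basic. So each $M_e$ bounds modulo $2$ in a finite complex mapping
to $\CB_e$. Here we may represent $\CB_e$ by configurations of high Sobolev
class. After thickening and smoothing the complex, we obtain an open set
$U_e\subset\R^k$, an embedding $\iota:M_e\to U_e$ with $\iota_*[M_e]=0$, and a
smooth map $\Gamma:U_e\to\CB_e$ such that $\Gamma\circ\iota$ is the
inclusion. We take the sets $U_e$ disjoint and in the same $\R^k$. Let
$Y_e\subset U_e$ be a compact set carrying a chain with boundary
$\iota(M_e)$.

For $w$ in a neighborhood of $Y_e$, there is a fixed finite set of indices
$j$ such that $\gamma=\sum|g_j|^2$ is positive on all of $X$ at the
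configuration $\Gamma(w)$. We use the Hilbert-Schmidt norm, so that
$g_jg_j^*=|g_j|^2$ on $L_1$. Write $\FF(\Gamma(w))=(\psi,\eta)$, where $\eta$ is
regarded as a form with values in $\mathfrak u(L_1)=i\R$. For the chosen
indices put
$$\beta_j(w)=\gamma^{-1}\,(g_j^*\psi,\ \eta\otimes\mathrm{id}),$$
and put $\beta_j(w)=0$ for the others. This is gauge invariant and smooth in
$w$. It vanishes on $\iota(M_e)$, and $\Gamma(w)$ solves the equations
perturbed by $Q(\beta(w))$. Using cutoff functions, extend $\beta(w)$ from the
sets $Y_e$ to all of $\R^k$. Let $R$ be so large that the ball of radius $R$
contains the sets $Y_e$.

Let $\rho:\R\to[0,1]$ be smooth, zero near $0$ and with $\rho(1)=1$. For a
finite dimensional subspace $\CP_1\subset\CP$ put
$$\beta(w,t,y)=\rho(t)\,(\beta(w)+y),\qquad
V=\{|w|<R,\ |t|<2,\ y\in\CP_1,\ |y|<\epsilon\}.$$
For the finitely many classes $e$ under consideration, the solutions with
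$|w|\le R$, $|t|\le2$ and $y=0$ form a compact set. By \ref{onto} we can
choose $\CP_1$ such that $Q(\CP_1)$ spans the cokernel of the linearized
equations at all of them. The family is then regular at those with
$\rho(t)\ne0$. At the others it is regular by \ref{metric}(2). For small
$\epsilon$ it follows that $M_e^V$ is a manifold. The pullback of $\tau$ is
Poincar\'e dual to the fiber $M_e\times\{0\}$.

The map $w\mapsto(\Gamma(w),w,1,0)$ takes $Y_e$ into $M_e^V$. So the cycle
$x\mapsto(x,\iota(x),1,0)$, $x\in M_e$, bounds in $M_e^V$. This cycle is
homotopic in $M_e^V$ to the fiber: first move $t$ to $0$, then move $w$ to
$0$.
\end{proof}

We can now prove the parity theorem.

\begin{proof}[Proof of Theorem \ref{parity}]
Fix $V$ and $\beta$ as in \ref{abelian}. Let $\CN$ be the space of gauge
classes of solutions of (\ref{monopole}), of all levels, with $\beta=\beta(v)$
and $v\in V$. The projection
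$$\pi:\CN\to V\times T$$
is proper. By \ref{onto} and the Sard-Smale theorem we can choose $\beta'$
such that all free solutions are regular. By (\ref{index}), those of level
$\ell$ then form a manifold of dimension $m+b+1-6\ell$.

Let $D\subset V$ be a small open ball around $0$ on whose closure $\beta$
vanishes, and let $D'$ be a small open ball in $T$. Put $B=D\times D'$. Over
$B$ the abelian solutions of class $0$ form the set $M_0\times B$. They have
level zero.

Consider the Kuranishi model along $\{x\}\times B$, for $x\in M_0$. Since $x$
is regular, the part of the equations fixed by the stabilizing circle is
solved by the implicit function theorem. The circle acts with weight one on
the remaining parts $H^1$ and $H^2$ of the kernel and the cokernel. Comparison
with (\ref{index}) gives $\dim_\C H^1-\dim_\C H^2=1$. So a neighborhood in
$\CN$ is the circle quotient of the zero set of an equivariant map
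$$\kappa:B\times H^1\to H^2,$$
which is defined for small $z\in H^1$ and does not depend on $v\in D$. The
zeros with $z\ne0$ are free solutions and hence regular. By shrinking $B$ we
may assume that the model extends beyond the closure of $B$.

Let $r$ be a small regular value of the function $|z|$ on the zero set. Let
$O_x$ and $\Sigma_x$ be the subsets of $\pi^{-1}(B)$ given in this model by
$|z|<r$ and $|z|=r$. Then $\Sigma_x\subset B\times\mathbb P(H^1)$ is the
transverse zero set of a section of $\mathcal O(1)\otimes H^2$. The rank of
this bundle equals the dimension of $\mathbb P(H^1)$. Hence
\begin{equation}\label{degree}
\pi:\Sigma_x\to B\quad\text{is proper and has odd degree.}
\end{equation}

Let $O$ be the union of the sets $O_x$, and let
$$R_0=\big(\bar O\cup(M_0^V\times T)\big)\setminus\pi^{-1}(B),\qquad
\CN'=\CN\setminus(O\cup R_0).$$
The space $\CN'$ is locally compact, and its open subset $\CN'\cap\pi^{-1}(B)$
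is proper over $B$. Pull back the generator of $H_c^{m+b}(B)$ to this subset
and extend it by zero. This gives a class
$$\alpha\in H^{m+b}_c(\CN').$$

Let $R_1$ be the union of $I\times V$ and the sets $M_e^V\times T$ with
$e\ne0$. This is a finite disjoint union of closed subsets of $\CN$, and it is
contained in $\CN'$. The restriction of $\alpha$ to $R_1$ is the pullback of
$\tau\times\xi$. It vanishes on $I\times V$ by \ref{instantons}, and on the
other pieces by \ref{abelian}.

Let $R_2$ be the set of free solutions of positive level. Then $R_1\cup R_2$
is closed in $\CN'$, and $\dim R_2\le m+b-5$. In the exact sequence
$$H^{m+b}_c(R_2)\to H_c^{m+b}(R_1\cup R_2)\to H_c^{m+b}(R_1)$$
the first group is zero. So $\alpha$ vanishes on $R_1\cup R_2$. It therefore
comes from a compactly supported class $\alpha'$ on
$\CN''=\CN'\setminus(R_1\cup R_2)$.

The space $\CN''$ consists of free solutions of level zero. It is a manifold
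of dimension $m+b+1$ whose boundary is the union of the sets $\Sigma_x$. Hence
$\alpha'$ evaluates to zero on this boundary. On the other hand $\alpha'$ and
$\alpha$ have the same restriction to each $\Sigma_x$, and by (\ref{degree})
this restriction evaluates to $1$. So $M_0$ has an even number of points.
\end{proof}

\section{Proof of the main theorem}

For $K$ torsion, \ref{main} is contained in the theorem of Bauer and Li. In
general we have to find a suitable class $L$. Assume for the moment that
$(X,\omega)$ is minimal, with $b^+\ge2$.

We use the following results of Taubes \cite{Taubes94}, \cite{Taubes96}. The
Seiberg-Witten invariant of $X$ is $\pm1$. If the moduli space $M_e$ is
nonempty for all perturbations, in particular if $e$ is basic, then $e$ is
represented by a $J$-holomorphic curve for every compatible almost complex
structure $J$. The curve may be reducible and have multiple components, and
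it is empty only if $e=0$. By charge conjugation, $K-e$ is basic whenever $e$
is.

\begin{lemma}\label{curves}
Let $e$ and $f$ be basic classes of the minimal manifold $X$.
\begin{enumerate}
\item $e\cdot f\ge0$ and $e^2=K\cdot e$.
\item If $e\ne0$, then $0<\omega\cdot e\le\omega\cdot K$.
\item If $K\cdot f=0$, then $e\cdot f=0$. If in addition $f\ne0$, then $X$
contains an embedded symplectic torus of square zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $J$ generic. An irreducible curve $C$ of geometric genus $g$ has
nonnegative index, that is $K\cdot C\le g-1$. The adjunction formula says
$C^2+K\cdot C\ge2g-2$, with equality only for embedded $C$. So $C^2\ge g-1$,
and a curve of negative square would be an exceptional sphere. Hence any two
curves intersect nonnegatively.

This gives $e\cdot f\ge0$ and $e\cdot(K-e)\ge0$. As $M_e$ has nonnegative
dimension $e^2-K\cdot e$, part (1) follows. Part (2) holds because $e$ and
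$K-e$ are represented by curves. If $K\cdot f=0$, the nonnegative numbers
$e\cdot f$ and $(K-e)\cdot f$ add up to zero. Each component $C$ of a curve in
the class $f$ then has $C^2=K\cdot C=0$, and so is an embedded torus.
\end{proof}

Conditions (ii) and (iii) of \ref{parity} can be arranged by blowing up. For
$L\in H^2(X;\Z)$ define the integer
$$\Delta(L)=1+\chi_h+\tfrac12(L^2+K\cdot L).$$

\begin{lemma}\label{blowup}
Suppose that $L\cdot e>e^2$ for all nonzero basic classes $e$ of the minimal
manifold $X$, and that $\Delta(L)\ge0$. Then
$$b^+\le 2K\cdot L+9+\sqrt{24\Delta(L)+9}.$$
If $\Delta(L)=0$, then $b^+\le2K\cdot L+6$.
\end{lemma}

\begin{proof}
By Gauss's theorem on triangular numbers,
$\Delta(L)=\sum_{i=1}^3m_i(m_i-1)/2$ with integers $m_i\ge1$. Since
$\sum(2m_i-1)^2=8\Delta(L)+3$, the Cauchy-Schwarz inequality gives
$$2(m_1+m_2+m_3)\le3+\sqrt{24\Delta(L)+9}.$$
Put $m_0=1$. Let $X'$ be the fourfold symplectic blow-up of $X$, with
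exceptional classes $\varepsilon_0,\dots,\varepsilon_3$, and set
$$K'=K+\sum \varepsilon_i,\qquad L'=L-\sum m_i\varepsilon_i .$$
Then $K'\cdot L'=K\cdot L+\sum m_i$ and $\Delta(L')=0$, which is (ii). The
class $L'$ is odd on the sphere $\varepsilon_0$, which is (iii).

By the blow-up formula \cite[\S2]{OS}, a basic class of $X'$ has the form
$e'=e+\sum a_i\varepsilon_i$ with $e$ basic for $X$. Its moduli space has
dimension $-\sum a_i(a_i-1)$, so all $a_i$ are $0$ or $1$. Therefore
$$L'\cdot e'-e'^2=(L\cdot e-e^2)+\sum a_i(m_i+a_i)$$
is positive unless $e'=0$, which is (i). The Seiberg-Witten invariant of $X'$
is odd, so \ref{parity} gives $b^+\le2K'\cdot L'+4$. This is the first claim.
If $\Delta(L)=0$, the single blow-up with $m_0=1$ suffices, and gives the
second.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Blowing down an exceptional sphere preserves $b^+$ and the integrality of
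$[\omega]$. It raises $K^2$ by one and lowers $K\cdot\omega$ by the area of
the sphere, which is at least one. So we may assume that $X$ is minimal, and
that $K\ne0$. As $K$ is basic, $K^2\ge0$ and $K\cdot\omega>0$. If $[\omega]$
is integral, we write $\omega$ also for a lift to $H^2(X;\Z)$.

Suppose first that $K\cdot f=0$ for some basic class $f\ne0$. Put
$L=K+\omega+tf$ with $t\in\Z$. By \ref{curves},
$$L\cdot e-e^2=\omega\cdot e>0$$
for every basic $e\ne0$, and $K\cdot L=K^2+K\cdot\omega$. Raising $t$ by one
raises $\Delta(L)$ by $\omega\cdot f$. So we can arrange
$0\le\Delta(L)<\omega\cdot f\le K\cdot\omega$. Then \ref{blowup} gives
$$b^+\le2(K^2+K\cdot\omega)+9+\sqrt{24K\cdot\omega}
\le 3(K^2+K\cdot\omega)+15 .$$

Suppose next that $K\cdot e>0$ for all basic $e\ne0$. By \ref{curves}(3) this
holds under the assumption of part (2). In particular $K^2\ge1$. Every class
$L=kK$ with $k\ge2$ satisfies $L\cdot e>e^2$ for these $e$, and
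$$\Delta(kK)=1+\chi_h+\tfrac12k(k+1)K^2 .$$
Take the least $k\ge2$ with $\Delta(kK)\ge0$. If $k\ge3$, minimality of $k$
gives $\Delta(kK)<kK^2$ and $\chi_h\le-2-k(k-1)K^2/2$. It follows that
$$b^+\ge\sigma=K^2-8\chi_h\ge8kK^2+17 .$$
But \ref{blowup} gives $b^+\le2kK^2+9+\sqrt{24kK^2}\le5kK^2+9$, a
contradiction. So $k=2$. Since $\chi_h\le(b^++1)/2$, lemma \ref{blowup} now
yields
$$b^+\le4K^2+9+\sqrt{12b^++72K^2+45}.$$
Solving for $b^+$, we obtain
$$b^+\le4K^2+15+\sqrt{120K^2+189}\le4K^2+11\sqrt{K^2}+29\le5K^2+60 .$$
This proves part (2), and together with the first case it proves the general
inequality.

Finally let $K^2=0$. For every basic $e$, the nonnegative numbers $K\cdot e$
and $K\cdot(K-e)$ add up to zero. By \ref{curves} the basic classes are
therefore pairwise orthogonal and have square zero. Let $S$ be the smallest
primitive sublattice of $H^2(X;\Z)/\text{torsion}$ which contains them. It is
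isotropic. Let $g>0$ generate the group of values of $\omega$ on $S$, and
choose $f\in S$ with $\omega\cdot f=g$. The intersection form is unimodular,
so there is an integral class $\omega'$ whose pairing with $S$ is that of
$\omega/g$.

The classes $L=\omega'+tf$ satisfy $L\cdot e>0=e^2$ for all basic $e\ne0$, and
$K\cdot L\le K\cdot\omega$. Raising $t$ by one raises $\Delta(L)$ by one. So we
can arrange $\Delta(L)=0$, and part (1) follows from \ref{blowup}.
\end{proof}

\end{document}
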